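\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\epsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{$q$-hypergeometric multisums and mixed mock modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which mixed mock modular forms can be written in terms of $q$-hypergeometric multisums. They are exactly those whose mock modular factors are, up to weakly holomorphic modular forms, mock theta functions of weight $1/2$ or $3/2$ or multiples of $E_2$. There is no restriction on the weight, the level or the number of summations. The main step is to attach to every multisum an involution which plays the role of the substitution $q\to q^{-1}$.
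\end{abstract}

\maketitle

\section{Introduction}

Ramanujan presented his mock theta functions as $q$-hypergeometric series, the best known being
\[
f(q):=\sum_{n\ge0}\frac{q^{n^2}}{(-q)_n^2},\qquad (a)_n=(a;q)_n:=\prod_{j=0}^{n-1}(1-aq^j).
\]
After Zwegers' thesis \cite{Zw} they came to be understood as mock modular forms whose shadows are unary theta series (see \cite{Za}). The two descriptions seem to have little in common. In 2000, Andrews proposed the general problem of describing the overlap between $q$-series and modular forms (see \cite{Andrews,LO}).

Progress on the mock modular side of this problem has come mostly through examples. For instance, the Bailey chain places $f(q)$ in the family
\begin{equation}\label{chain}
\sum_{n_k\ge\cdots\ge n_1\ge0}\frac{q^{n_k^2+\cdots+n_1^2}}{(q)_{n_k-n_{k-1}}\cdots(q)_{n_2-n_1}(-q)_{n_1}^2}.
\end{equation}
These are \emph{mixed} mock modular forms, meaning sums of products of modular forms and mock modular forms. Lovejoy and Osburn \cite{LO} used a change of base to obtain families of multisums which are pure mock theta functions. In these and in all other known examples, the shadows are unary theta series or constants. Yet every holomorphic modular form is the shadow of some mock modular form. We prove that no other shadow can occur.

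We first fix terminology. Write $e(z)=e^{2\pi iz}$ and $q=e(\tau)$, where $\tau\in\HH$. A \emph{multisum} is a series
\begin{equation}\label{multisum}
\sum_{n\in P\cap\Z^d}e(\alpha\cdot n)\,q^{Q(n)}\prod_i(c_i;q^{d_i})_{L_i(n)}^{\pm1}.
\end{equation}
Here $P$ is a rational polyhedron, $\alpha\in\Q^d$, and $Q$ is a rational polynomial of degree at most two with $Q(n)\ge\delta|n|-C$ on $P\cap\Z^d$ for some $\delta>0$. The $L_i$ are integral affine forms which are nonnegative on $P\cap\Z^d$, the $d_i$ are positive rationals, and each $c_i$ is a root of unity times a rational power of $q$. No denominator may vanish. This class contains \eqref{chain}, the series of \cite{LO}, Nahm sums and, by Euler's identities, the products $(c_i;q^{d_i})_\infty^{\pm1}$.

All modular forms have weight in $\frac12\Z$ and belong to congruence subgroups. A \emph{mock modular form} of weight $k$ is the holomorphic part $F$ of a harmonic weak Maass form $\widehat F$ whose shadow $\xi_k\widehat F$ is a holomorphic modular form of weight $2-k$, not necessarily cuspidal. We say that $F$ is of \emph{theta type} if its shadow is constant or is a linear combination of the series
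\[
\sum_{n\equiv a\ (\mathrm{mod}\ m)}n^\nu q^{cn^2},\qquad \nu\in\{0,1\},\quad c\in\Q_{>0}.
\]
Thus $F$ is weakly holomorphic, or a mock theta function of weight $1/2$ or $3/2$, or a multiple of $E_2$ plus a weakly holomorphic form. Our main result is the following.

\begin{thm}\label{main}
Let $H=\sum_i f_iF_i$, where the $f_i$ are linearly independent weakly holomorphic modular forms, the $F_i$ are mock modular forms, and the terms have the same total weight. The following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is a $\C$-linear combination of multisums.
\item[(ii)] $H$ is a quotient of two such linear combinations.
\item[(iii)] Every $F_i$ is of theta type.
\end{enumerate}
\end{thm}

Any mixed mock modular form can be written with linearly independent $f_i$. The case of a single term gives the answer for pure mock modular forms.

\begin{cor}\label{pure}
A multisum which is a mock modular form with nonzero shadow has weight $1/2$, $3/2$ or $2$. In the first two cases it is a mock theta function. In the third it is a multiple of $E_2$ plus a weakly holomorphic form.
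\end{cor}

Earlier results in this direction rest on the arithmetic of the Fourier coefficients. Bruinier and Ono \cite{BO} related the transcendence of coefficients in weight $1/2$ to Heegner divisors, and Cheng and Duncan \cite{CD} used this to classify the optimal mock Jacobi forms of weight one with algebraic coefficients. Much less is known in other weights. Forms with CM shadows can have algebraic coefficients \cite{BOR}. In weight one the coefficients are expected to be logarithms of algebraic numbers \cite{DL}, but this is open in general. Except in integral weights $k\le0$, our proof makes no use of the coefficients of the $F_i$.

We look instead at the other side of the unit circle. It has long been observed that replacing $q$ by $q^{-1}$ in a series for a mock theta function often produces a false theta function \cite{BFR,LZ}. For a general multisum the result diverges, and it depends on the series rather than on the function. We replace this substitution by an involution which compares two analytic continuations of the modular transformation law, one across each half of the real axis. We show that it is given by $q$-series with coefficients in a finitely generated ring (Theorem \ref{reflection}).

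For a mock modular form of weight $k\in\frac12+\Z$ with shadow $\sum b(n)q^n$, the involution produces $\sum\overline{b(n)}n^{k-1}q^n$. So the shadow is supported on finitely many square classes. In weight one the two continuations differ by a logarithmic monodromy, which cannot have order two.

The continuations are supplied by state integrals. Their relation to $q$-series was developed in important families by Garoufalidis with Kashaev \cite{GK}, Zagier \cite{GZ} and Wheeler \cite{GW}. The idea of viewing a matrix of state integrals as the modular cocycle of a $q$-difference equation is theirs. The explicit residue expansions used there are not available for a general multisum. We argue instead by growth, in the spirit of the theory of slopes in \cite{RSZ}.

In Section 2 we reduce to Nahm sums. Their transformation law is obtained in Section 3 and the involution in Section 4. Section 5 treats integral weights $k\le0$, which the involution does not detect. Theorem \ref{main} is proved in Section 6.

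\section{Nahm sums and $q$-difference equations}

Let $A$ be a symmetric $r\times r$ integer matrix with columns $A_j$, such that $n^TAn\ge0$ for $n\in\Z_{\ge0}^r$. For $u\in\C^r$ put $x_j=e(u_j)$ and
\[
Y(u)=Y_A(u;\tau):=\sum_{n\in\Z_{\ge0}^r}\frac{q^{n^TAn/2}x^n}{(q)_{n_1}\cdots(q)_{n_r}}.
\]
This converges for $|x_j|<1$. With $e_j$ the standard basis of $\Z^r$, it solves
\begin{equation}\label{E}
f(u)-f(u+\tau e_j)=e(u_j+A_{jj}\tau/2)\,f(u+\tau A_j),\qquad 1\le j\le r.
\end{equation}
Let $y_j$ be the operator $x_j\mapsto qx_j$. Let $M$ be the left module over $\Q(q^{1/2},x)\langle y^{\pm1}\rangle$ with one generator $\mathbf 1$ and relations \eqref{E}.

\begin{lem}\label{module}
The module $M$ is nonzero and finite dimensional. For every field $K\supseteq\Q(q^{1/2})$, the corresponding module over $K(x)$ is simple, and its endomorphisms are the scalars in $K$. There is a basis $y^{m_1}\mathbf 1,\dots,y^{m_n}\mathbf 1$ with $m_1=0$ in which the matrices $B_m(x;q)$ of the operators $y^m$, $m\in\Z^r$, have no pole along $q^{1/2}=1$.
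\end{lem}

\begin{proof}
The elements $X_j=q^{A_{jj}/2}x_jy^{A_j}$ commute, and the relations read $X_j\mathbf 1=(1-y_j)\mathbf 1$. The module they define over $K[x^{\pm1}]\langle y^{\pm1}\rangle$ is the increasing union of the cyclic modules $K[y^{\pm1}]X^{-m}\mathbf 1$. It therefore embeds in $K(y)$, where $X_j$ acts by the substitution $y_j\mapsto y_j/q$ followed by multiplication by $1-y_j$. A nonzero submodule meets $K[y^{\pm1}]$ in a nonzero ideal which is stable under each substitution $y_j\mapsto qy_j$. Such an ideal contains a monomial, so the module is simple.

The words of length at most $d$ in $x^{\pm1},y^{\pm1}$ span a subspace of dimension $O(d^r)$, so the rank over $K[x^{\pm1}]$ is finite. It is positive because no nonzero polynomial in $x$ annihilates $Y$. Localization and Schur's lemma over $\overline K$ give the first two assertions.

For the last one, complete $M$ at $q^{1/2}=1$. The $y_j$ are commuting operators which are semilinear for isometric automorphisms. By the slope decomposition \cite[Ch.~14]{Ke}, after passing to a root $\pi$ of the uniformizer, the completion is a direct sum of pieces with the following property. For some $\xi\in\Z^r$, the operators $z_j=\pi^{-\xi_j}y_j$ generate a bounded group.

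On such a piece, take the lattice generated by the image of $\mathbf 1$ under this group and reduce it modulo $\pi$. The $x_j$ and $z_j$ now commute. Hence the lowest order parts in $\pi$ of the expressions
\[
1-\pi^{\xi_j}z_j-\pi^{A_j\cdot\xi}x_jz^{A_j}
\]
have a common zero $z$ with nonzero coordinates in $\overline{\Q(x)}$. Let $J$ be the set of $j$ for which $x_j$ occurs in the lowest order part. If $j\notin J$, then $\xi_j=0$ and $z_j=1$. If $j\in J$, then $x_j$ is a rational function of $(z_i)_{i\in J}$ of degree zero for the weights $\xi$. As these $|J|$ functions are algebraically independent, $\xi=0$.

Thus the $y^m\mathbf 1$ generate a lattice over the local ring at $q^{1/2}=1$. We choose a basis among them and translate it so that $m_1=0$.
\end{proof}

For a solution $f$ of \eqref{E}, the column $\mathbf f(u)=(f(u+\tau m_a))_a$ satisfies
\begin{equation}\label{system}
\mathbf f(u+\tau m)=B_m(e(u);q)\,\mathbf f(u),\qquad m\in\Z^r.
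\end{equation}
Conversely, every solution of \eqref{system} arises in this way. In particular, $Y$ is meromorphic on $\C^r\times\HH$.

A \emph{torsion point} is a point $u_0\in\Q^r+\Q^r\tau$. The \emph{Laurent coefficients} of a meromorphic function at $u_0$ are the coefficients of its iterated Laurent expansion in the coordinates of $t=u-u_0$. They are meromorphic functions of $\tau$.

\begin{lem}\label{reduction}
Given finitely many multisums, replace $q$ by a suitable power of $q$. Then there are $A$, $N$ and a torsion point $u_0$ such that each multisum lies in the field generated over $\C(q^{1/N})$ by the ratios of the Laurent coefficients of $Y_A$ at $u_0$.
\end{lem}

\begin{proof}
Treating finitely many values of each $L_i$ separately, we may assume that each $c_i$ has positive order in $q$. The lattice points of a rational polyhedron form a finite disjoint union of translates of free monoids. So we may assume that $P=\R_{\ge0}^d$ and that the $L_i$ have nonnegative coefficients. After rescaling $q$, the $d_i$ and the quadratic part of $Q$ are integral.

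Insert the factors $(q)_{n_j}/(q)_{n_j}$. Rewrite every Pochhammer symbol except the new denominators using
\[
(c;q^d)_L=\prod_{\gamma^d=c}\frac{(\gamma)_\infty}{(\gamma q^L)_\infty},
\]
and expand each $(\gamma q^L)_\infty^{\pm1}$ by Euler's identities. The exponent of $q$ still grows at least linearly in all the variables. The constants $1/(\gamma)_\infty$ are values of $Y_0$. Hence it suffices to treat values $Y_A(u_0)$, where the series converges in a neighborhood of $u_0$.

Write $Y_A=\sum a_nx^n$ and $|n|=\sum n_j$. By Euler's identities,
\[
\sum_n a_nx^n\frac{(z'q^{|n|})_\infty}{(zq^{|n|})_\infty}
\]
is a Nahm sum in two more variables, up to a torsion translation. After multiplication by $1-z$ it is holomorphic near $(u,z,z')=(u_0,1,1)$, with linear terms
\[
(1-z')+(1-z)\bigl(Y_A(u_0)-1\bigr).
\]
This recovers $Y_A(u_0)$ from ratios of Laurent coefficients. For several values, take the product of these Nahm sums in disjoint sets of variables.
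\end{proof}

\section{State integrals and modular transformations}

Throughout, $\ep=\pm1$, $\C_\ep=\{\tau:\ep\tau\notin(-\infty,0]\}$ and
\[
p=e(1/\tau),\qquad \omega=\ep+\tau,\qquad \beta=\operatorname{Re}\bigl(\sqrt{\ep\tau}+1/\sqrt{\ep\tau}\bigr)>0.
\]
Faddeev's quantum dilogarithm $\Phi_+(z;\tau)$ is meromorphic on $\C\times\C_+$. For $\tau\in\HH$ it equals $(qe(z);q)_\infty/(e(z/\tau);p^{-1})_\infty$. Put $\Phi_-(z;\tau)=1/\Phi_+(z-1+\tau;-\tau)$.

We recall some standard consequences of Faddeev's integral formula (see \cite{Fa} and the appendix of \cite{AK}). The poles of $\Phi_\ep$ lie in $\ep\Z_{\ge0}+\tau\Z_{\ge0}$, and
\begin{equation}\label{Phi}
\Phi_\ep(z-\tau)=(1-e(z))\Phi_\ep(z),\qquad \Phi_\ep(z-\ep)=(1-e(\ep z/\tau))\Phi_\ep(z).
\end{equation}
For real $t$ we have
\begin{equation}\label{Phibound}
\log|\Phi_\ep(-c\omega+i\sqrt{\ep\tau}\,t)|=\pi\beta(1-2c)\min(t,0)+O(|\tau|+|\tau|^{-1}),
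\end{equation}
uniformly for $c$ in compact subsets of $(0,1)$ and $\arg\ep\tau$ in compact subsets of $(-\pi,\pi)$.

Define
\[
Z_\ep(u;\tau):=\int_{(-\omega/4+i\sqrt{\ep\tau}\,\R)^r}e\Bigl(\frac{z^TAz+2z\cdot u}{2\tau}\Bigr)\prod_j\Phi_\ep(z_j)\,dz.
\]
By \eqref{Phibound}, the integral converges absolutely on the \emph{tube}
\[
u=\omega\Bigl(\xi+\tfrac14\sum_jA_j\Bigr)+i\sqrt{\ep\tau}\,s,\qquad \xi\in(0,\tfrac14)^r,\quad s\in\R^r.
\]
It is a Fourier transform in $s$, so it is not identically zero. For $\xi$ in a compact set, it is $O(e^{C|s|})$ when $\tau$ is fixed. It is $O(e^{C/|\tau|})$ when $u$ is bounded and $\tau\to0$ with $|\arg\ep\tau|\le3\pi/4$.

\begin{prop}\label{Z}
The function $Z_\ep$ extends meromorphically to $\C^r\times\C_\ep$. It satisfies \eqref{E}, and also \eqref{E} with $(u,\tau)$ replaced by $(\ep u/\tau,1/\tau)$, that is,
\begin{equation}\label{Edual}
f(u)-f(u+\ep e_j)=e\bigl((\ep u_j+A_{jj}/2)/\tau\bigr)f(u+\ep A_j).
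\end{equation}
\end{prop}

\begin{proof}
Translation by $\tau$ changes $\xi$ by $|\tau|/(1+|\tau|)$. So for small $\tau$, any fixed number of such translations can be made inside the tube. The left side of \eqref{E} inserts the factor $1-e(z_j)$ in the integral. Applying \eqref{Phi} and shifting $z_j$ by $\tau$, which crosses no pole, gives the right side. Hence \eqref{system} holds on a thinner tube, and it continues $Z_\ep$ to all $u\in\C^r$.

Now we use the Hartogs--Levi theorem \cite[Ch.~1]{Si}. If $U\subset\C^r$ is a ball, $D$ is a domain and $D_0\subset D$ is open and nonempty, then a meromorphic function on $(U\times D)\cup(\C^r\times D_0)$ extends to $\C^r\times D$. Centering $U$ in the tube gives the continuation to $\C^r\times\C_\ep$.

For large $\tau$ it is translation by $\ep$ which is small compared to the tube, and the same computation proves \eqref{Edual}. Both equations persist under continuation.
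\end{proof}

Put $W_\ep(u)=\bigl(Z_\ep(u+\tau m_a+\ep m_b)\bigr)_{a,b}$, and let $\tilde B_m(\tu)$ be the inverse transpose of $B_m(e(\tu);p)$. Then
\begin{equation}\label{W}
W_\ep(u+\tau m)=B_m(e(u);q)W_\ep(u),\qquad W_\ep(u+\ep m)=W_\ep(u)\tilde B_m(\ep u/\tau)^{-1}.
\end{equation}

We call $\tau$ \emph{generic} if it is small, $\pi/4<|\arg\tau|<3\pi/4$, and $q$ and $p$ are transcendental. Other parameters are generic if they avoid countably many proper analytic subsets. It suffices to prove meromorphic identities for generic values. We shall use the classical fact that a meromorphic function on $(\C^*)^r$ which is rational on generic coordinate lines is rational.

A meromorphic function of $s\in\C$ is \emph{tempered} if, in every strip around $i\sqrt{\ep\tau}\,\R$, it is holomorphic and $O(e^{C|s|})$ for large $|s|$. Let $0\neq v\in\Z^r$, and let $\tau$ and $u$ be generic. Then $s\mapsto W_\ep(u+sv)$ is tempered, because a bounded number of applications of \eqref{system} brings the argument into the tube.

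\begin{lem}\label{rankone}
Let $\tau\notin\R$. Let $w(s)$ be a tempered matrix function of rank one satisfying
\[
w(s+\tau)=B(e(s))w(s),\qquad w(s+\ep)=w(s)B'(e(\ep s/\tau)),
\]
where $B$ and $B'$ are invertible matrices of rational functions. Then the column space of $w$ is a rational function of $e(s)$. If $w$ is a scalar, then $1/w$ is tempered.
\end{lem}

\begin{proof}
We treat the end where $x=e(s)$ and $x'=e(\ep s/\tau)$ tend to zero, the other being similar. By the difference equations, $w$ is holomorphic wherever $x$ and $x'$ are both small. Its column space depends only on $x$, and its row space only on $x'$. So
\[
w=d(s)\,a(x)\,a'(x'),
\]
where the column $a$ and the row $a'$ are holomorphic and nowhere zero on punctured discs, and $d$ is holomorphic.

The ratio $d(s+\tau)/d(s)$ is a unit on a punctured disc, say $x^m\exp(\sum g_nx^n)$. Multiplying $a$ by $\exp\bigl(\sum_{n\ne0}g_nx^n/(q^n-1)\bigr)$ makes this ratio a monomial. We do the same for $a'$. Then $d$ extends to an entire theta function for the lattice $\Z+\tau\Z$. It is therefore $e(\alpha s^2/\tau+\alpha's+\alpha'')$, with $\alpha\in\frac12\Z$, times a product of $\nu\ge0$ translates of Jacobi's theta function.

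Take the mean of $\log|w|$ over a period parallelogram at distance $R$ along the ray. The exponential contributes $O(R)$, and each theta factor contributes at least $cR^2$ with $c>0$. The means of $\log|a|$ and $\log|a'|$ are convex in $R$, so they are at least $-O(R)$. The total is at most $O(R)$. Hence $\nu=0$, and the mean of $\log|a|$ on the circle $|x|=\rho$ is $O(\log1/\rho)$.

The ratios of the entries of $a$ thus have logarithmic Nevanlinna characteristic, so they are meromorphic at $0$. In the scalar case we start with $a=a'=1$. The correcting factors are then holomorphic units at $0$, and $\nu=0$ gives the last assertion.
\end{proof}

Choose an open convex cone in $\R_{>0}^r$ along which every denominator in the matrices $B_{\pm e_j}^{\pm1}$ has a single dominant monomial in $x$. For generic $\tau$ and a sufficiently deep translate $\mathcal C$ of this cone, put
\[
\Omega=\{u:\im u\in\mathcal C,\ \im(\ep u/\tau)\in\mathcal C\}.
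\]
Within any fixed distance of $\Omega$, we may suppose that the matrices in \eqref{W} for $m=\pm e_j$ are holomorphic and invertible.

\begin{prop}\label{invertible}
For generic $\tau$, the matrix $W_\ep$ is invertible. Both $W_\ep$ and $W_\ep^{-1}$ are tempered on generic lines $u+\C v$ and holomorphic on $\Omega$.
\end{prop}

\begin{proof}
Apply Lemma \ref{rankone} to the highest nonzero exterior power of $W_\ep$. The column space of $W_\ep$ is rational in each $x_j$, hence rational. It is stable under \eqref{system}, so it is everything by Lemma \ref{module}. The scalar case of Lemma \ref{rankone}, applied to $\det W_\ep$, shows that $W_\ep^{-1}$ is tempered.

Suppose that $W_\ep^{\pm1}$ has a pole in $\Omega$. Choose a generic line meeting the polar divisor transversally there, with direction $v\in\Z^r$ inside the cone. By \eqref{W}, the restriction to this line has poles throughout a translate of a quadrant of the lattice $\Z+\tau\Z$. This quadrant contains the direction $i\sqrt{\ep\tau}$, which contradicts temperedness.
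\end{proof}

We can now state the transformation law.

\begin{prop}\label{law}
For $\tau\in\HH$, define $G_\ep$ by $\mathbf Y(u)=W_\ep(u)G_\ep(\ep u/\tau)$. Then $G_\ep(\tu)$ is $\Z^r$-periodic. Up to factors depending only on $\tau$, we have $G_+=G_-$, and this function of $\tu$ is unchanged under $1/\tau\mapsto1/\tau+2$.
\end{prop}

\begin{proof}
Take $\tau$ generic. By \eqref{W}, each of the functions in question is a periodic solution of $G(\tu+m/\tau)=\tilde B_m(\tu)G(\tu)$. By Proposition \ref{invertible}, it is holomorphic for $\im\tu\in\mathcal C$.

If $G$ is any such solution, then $W_+(u)G(u/\tau)$ is a periodic solution of \eqref{system}. It is holomorphic on $\Omega$, hence for $\im u\in\mathcal C$. Its first entry is therefore a Laurent series $\sum c_nx^n$. By \eqref{E}, $(1-q^{n_j})c_n$ is a power of $q$ times $c_{n-e_j}$. This forces the series to be a multiple of $Y$, so $G$ is unique up to a scalar.
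\end{proof}

Let $\cG_\ep$ be the field of meromorphic functions on $\C_\ep$ which, for small $\tau$ with $|\arg\ep\tau|<2\pi/3$, are quotients of holomorphic functions of size $O(e^{C/|\tau|})$.

\begin{prop}\label{growth}
The Laurent coefficients of $W_\ep$ at a torsion point $u_0$ lie in $\cG_\ep$.
\end{prop}

\begin{proof}
Using \eqref{W}, we may move $u_0$ into $\Omega$ for some generic $\tau$, so that the expansion is a Taylor series. It suffices to treat the column $\mathbf Z_\ep$. Its Taylor coefficients are linear combinations of those of the functions $z(s)=\mathbf Z_\ep(u_0+sv)$, where $v$ runs over sufficiently general lattice vectors in any given open cone.

We choose the cone pointing from $u_0$ into the tube. Then there is $\lambda>0$ with the following property. Let $\rho$ be small, let $|\tau|/\rho$ be close to $1$ with $|\arg\ep\tau|\le3\pi/4$, and put $K=\lfloor\lambda/\rho\rfloor$. Then $z(s+K\tau)$ is holomorphic and $O(e^{C/\rho})$ for $s$ in a fixed disc around $0$.

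Let $P(e(s),q)$ be a denominator of $B_v^{-1}$ on our line. By the last part of Lemma \ref{module} and the choice of $v$, we may assume $P(X,1)\ne0$. By \eqref{system},
\[
z(s)\prod_{0\le k<K}P(q^ke(s),q)
\]
is holomorphic and $O(e^{C/\rho})$. Let $\pi_k(\tau)$ be the leading Taylor coefficient in $s$ of the $k$th factor, so that $\pi_k=P(q^k,q)$ for large $k$. If $c(\tau)$ is a Taylor coefficient of $z$, then $c$ times a fixed power of $\prod\pi_k$ is holomorphic and $O(e^{C/\rho})$.

Let $\nu$ be the order of $P(X,1)$ at $X=1$. For large $k$, the coefficient of $\tau^\nu$ in $\pi_k$ is a polynomial in $k$ of degree $\nu$. So the maximum of $|\pi_k|$ on $|\tau|=\rho$ is $\gg(k\rho)^\nu$. For the finitely many other $k$ it is at least a power of $\rho$. Also, the $\pi_k$ are uniformly bounded on $|\tau|\le8\rho$. By Jensen's formula, the number of zeros of $\pi_k$ in $|\tau|\le2\rho$ and the mean of $\bigl|\log|\pi_k|\bigr|$ on that disc are $O(1+|\log((k+1)\rho)|)$. The sum of these bounds over $k<K$ is $O(1/\rho)$.

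It follows that, near $0$ in the sector, $c$ has $O(1/\rho)$ poles $\tau_n$ with $|\tau_n|\ge\rho$. Hence $\Pi=\prod(1-\tau_n^2/\tau^2)$ is $O(e^{C/|\tau|})$. Moreover, the mean of $\log^+|c|$ on a disc of radius comparable to $|\tau|$ around $\tau$ is $O(1/|\tau|)$. By subharmonicity, the holomorphic function $c\,\Pi$ is also $O(e^{C/|\tau|})$.
\end{proof}

Let $\cP$ and $\tilde\cP$ be the fields of meromorphic functions on $\HH$ which have a positive integer period in $\tau$ and in $1/\tau$, respectively. Let $\cP_0\subset\cP$ consist of the functions which are meromorphic on $\C$. Let $\tilde\cP_0=\bigcup_N\C(p^{1/N})$.

\begin{lem}\label{disjoint}
The field $\cG_\ep$ is linearly disjoint from $\cP$ over $\cP_0$, and from $\tilde\cP$ over $\tilde\cP_0$.
\end{lem}

\begin{proof}
The field $\cG_\ep$ is stable under translation of $\tau$, or of $1/\tau$, by $\ep N$. So a shortest $\cG_\ep$-linear relation among periodic functions has periodic coefficients, once one coefficient is normalized to be $1$. A periodic element of $\cG_\ep$ is meromorphic in the whole plane of the relevant variable. This proves the first claim.

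For the second, let $g\in\cG_\ep$ have period $N$ in $\sigma=1/\tau$. A function of exponential type in a sector of opening greater than $\pi$ has $O(R)$ zeros of modulus at most $R$ in any smaller sector, by Carleman's formula \cite[Ch.~1]{GO}. So for each constant $c$, the zeros of $g-c$ fall into finitely many classes modulo $N$, unless $g=c$. By Picard's theorem, $g$ is rational in $e(\sigma/N)$.
\end{proof}

\section{An involution on the lower half-plane}

The matrices $W_+$ and $W_-$ are both defined for $\im\tau<0$, where $|p|<1$. We compare them by means of
\[
\Theta(\tu):=W_+(\tau\tu)^{-1}W_-(\tau\tu).
\]
By \eqref{W}, $\Theta$ is a $\Z^r$-periodic solution of
\begin{equation}\label{Xi}
\Xi(\tu+m/\tau)=\tilde B_m(\tu)\,\Xi(\tu)\,\tilde B_{-m}(-\tu)^{-1}.
\end{equation}
In this section we write $x=e(\tu)$.

Let $\cO$ be the field of functions which are meromorphic on the lower half-plane outside a discrete set. Let $\cA\subset\cO$ consist of the functions of some $p^{1/N}$ which are meromorphic at $0$ and at all but finitely many points of the unit disc, and whose Laurent coefficients at $0$ lie in a finitely generated subring of $\C$. This is a field. We call a function \emph{arithmetic} at a point $\tu_0\in\Q^r+\Q^r/\tau$ if its Laurent coefficients there lie in $\cA$.

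Given finitely many nonzero Laurent polynomials in $x$ and $p^{1/2}$, we call $\tu_0$ \emph{admissible} for them if, after the substitution $x=e(\tu_0+t)$, the lowest order term in $p$ of each one is a monomial in $e(t)$. This can always be arranged by adding an element of $\Z^r/\tau$ to $\tu_0$.

\begin{lem}\label{recessive}
Let $a_0,\dots,a_d$ be polynomials over $\Q[x^{\pm1},p^{\pm1/2}]$ with $a_0a_d\ne0$. Consider the sequences satisfying $\sum_ia_i(p^l)f_{l+i}=0$ for large $l$. Let $V$ be the space of those which are $O(C^l)$ for some $C$, and let $V'$ be the space of those which are $O(C^l)$ for every $C>0$.

There is a nonzero Laurent polynomial $a(x,p)$ such that, where $a\ne0$, both spaces locally have holomorphic bases with locally uniform bounds. At a point admissible for $a$, the bases may be chosen arithmetic. For $V'$, the sums $\sum_lf_l(p^bx_j^{\pm1})^l$ with $b\in\Z$ are then arithmetic as well.
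\end{lem}

\begin{proof}
Consider the $i$ for which $a_i$ has least order at $0$. Let $k$ be the largest of them in the case of $V$, and the smallest in the case of $V'$. Let $a$ be the product of the lowest coefficients of these two $a_k$. Write the recurrence as
\[
f_{l+k}=-\sum_{i\ne k}\frac{a_i(p^l)}{a_k(p^l)}f_{l+i}\qquad(l\ge l_0),
\]
with $f_{l_0},\dots,f_{l_0+k-1}$ prescribed. The coefficients are bounded, and they are $O(|p|^l)$ on one side of $k$. So the right side is a contraction for the norm $\sup|f_l|C^{-l}$, provided $C$ is large (respectively small) and then $l_0$ is large. The fixed points form a space of dimension $k$. These spaces are nested as $C$ varies, hence equal.

Near an admissible point and near $p=0$, the same argument works uniformly with $C=|p|^{-c}$ (respectively $|p|^c$) for any large $c$. The iteration converges both uniformly and in powers of $p$. Only finitely many constants are inverted, so all coefficients lie in $R[e(\pm t)]$ for one finitely generated ring $R$. In the case of $V'$, the order of $f_l$ in $p$ grows faster than linearly. This gives the remaining assertions.
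\end{proof}

\begin{prop}\label{Theta}
The matrix $\Theta(\tu)\Theta(-\tu)$ is a scalar depending only on $\tau$. At each point of $\Q^r+\Q^r/\tau$, some multiple of $\Theta$ by a nonzero element of $\cO$ is arithmetic.
\end{prop}

\begin{proof}
For a periodic matrix function $\Xi$ put
\[
\Xi_m(\tu)=\tilde B_m(\tu)\,\Xi(\tu)\,\tilde B_m(-\tu)^{-1}.
\]
We say that $\Xi$ is \emph{regular} on a line parallel to $e_j$ if, on each compact subset of the line, the matrices $\Xi_{\pm le_j}$ are holomorphic and $O(C^l)$ for all large $l$.

By \eqref{W}, for $v=\pm e_j$, $u=\tau\tu$ and any integer $k$,
\[
\Theta_{lv}(\tu)=W_+\bigl(u+(l-k\tau)v\bigr)^{-1}\,W_-\bigl(u+(-l-k\tau)v\bigr).
\]
If $k=\lfloor l/|\tau|\rfloor$, then $\ep l-k\tau$ lies within bounded distance of $i\sqrt{\ep\tau}\,\R$ for both signs. So for generic $\tau$, Proposition \ref{invertible} shows that $\Theta$ is regular on generic coordinate lines. The inverses $\Theta_{lv}^{-1}$ satisfy the same bounds.

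The matrix $\varrho(\tu)=\Theta(\tu)\Theta(-\tu)$ satisfies
\[
\varrho(\tu+m/\tau)=\tilde B_m(\tu)\varrho(\tu)\tilde B_m(\tu)^{-1}=\Theta_m(\tu)\Theta_m(-\tu).
\]
Hence on generic coordinate lines it is holomorphic with polynomial growth near $x_j=0$ and $x_j=\infty$. It is therefore rational. By Lemma \ref{module}, applied to the dual module, it is a scalar. This proves the first assertion.

Now fix $j$, and regard $\tau$ and the other coordinates as generic parameters. Let $\mathcal T_j$ be the space of regular periodic meromorphic solutions of \eqref{Xi} for $m=e_j$. For $\Xi\in\mathcal T_j$, the argument just given shows that $\Xi\Theta^{-1}$ is rational in $x_j$ and commutes with the $j$th shift. The rational matrices which commute with this shift form a finite dimensional space $E_j$ over the functions of the other variables. It has a basis defined over $\Q(p^{1/2},x)$.

We claim that $\mathcal T_j$ has an arithmetic basis at a suitable admissible point. Let $P(x_j)$, normalized by $P(0)=1$, be a common denominator in $x_j$ of the matrices $\tilde B_{\pm e_j}(\pm\tu)^{\pm1}$ and of their images under $x_j\mapsto1/x_j$. Put $\Pi(X)=\prod_{k\ge0}P(p^kX)$. The holomorphy required for regularity is equivalent to the statement that
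\[
\Pi(p^lx_j)\,\Pi(p^l/x_j)\,\Xi_{\pm le_j}
\]
is holomorphic on $\C^*$ for every $l\ge0$.

Each entry of this matrix satisfies a fixed linear $p$-difference equation with polynomial coefficients. So the coefficients of its Laurent series in $x_j$ satisfy a recurrence as in Lemma \ref{recessive}. Holomorphy on $\C^*$ means that both tails lie in the corresponding spaces $V'$. Thus each holomorphy condition says that certain entries lie in a finite dimensional space with an arithmetic basis.

Next, each entry of $\Xi_{\pm le_j}$ satisfies a fixed recurrence in $l$. The bound required for regularity says that this sequence lies in the corresponding space $V$. It suffices to ask this for generic $x_j$, by the uniformity in Lemma \ref{recessive} and the maximum principle. These conditions and \eqref{Xi} are linear with arithmetic coefficients. Finitely many of them suffice, and we choose a point $\tu_0$ which is admissible for all of them and for all $j$. This proves the claim.

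Expand everything in iterated Laurent series in $t=\tu-\tu_0$ over $\cO$. Let $\lambda:\cO\to\cA$ be an $\cA$-linear map, and apply it to coefficients. We have $\Theta=\sum c_i\Xi^{(i)}$, where the $\Xi^{(i)}\in\mathcal T_j$ are arithmetic and the $c_i$ are independent of $t_j$. So $\lambda(\Theta)=\sum\lambda(c_i)\Xi^{(i)}$. Hence $\lambda(\Theta)\Theta^{-1}$ is a combination of elements of $E_j$ with coefficients independent of $t_j$.

This holds for every $j$. After clearing a fixed denominator, $\lambda(\Theta)\Theta^{-1}$ is a polynomial of bounded degree in each $x_j$ separately. It is therefore a matrix over $\cO(x)$, and it commutes with all the shifts. By Lemma \ref{module} it is a scalar in $\cO$. Choosing $\lambda$ with $\lambda(\Theta)\ne0$ proves the second assertion at $\tu_0$. By \eqref{Xi}, it holds on all of $\tu_0+\Z^r/\tau$.
\end{proof}

We now come to our key result. For a field $\tilde\cP_0\subseteq\tilde L\subseteq\tilde\cP$, let $R(\tilde L)$ be the total ring of fractions of $\cO\otimes_{\tilde\cP_0}\tilde L$. By Lemma \ref{disjoint}, the compositum $\cG_\ep\tilde L$ is the fraction field of $\cG_\ep\otimes_{\tilde\cP_0}\tilde L$. So there is an embedding
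\[
\phi_\ep:\cG_\ep\tilde L\longrightarrow R(\tilde L)
\]
which continues the elements of $\cG_\ep$ to the lower half-plane and leaves the elements of $\tilde L$ alone.

\begin{thm}\label{reflection}
Given finitely many multisums, replace $q$ by a suitable power of $q$. Then they lie in a field $L\subseteq\cP$ for which there is a field $\tilde\cP_0\subseteq\tilde L\subseteq\tilde\cP$ with $\cG_\ep L=\cG_\ep\tilde L$ for both signs. Moreover, there is an $\cO$-algebra automorphism $\theta$ of $R(\tilde L)$ such that
\begin{enumerate}
\item[(a)] $\theta\circ\phi_+=\phi_-$ on $L$;
\item[(b)] $\theta^2=1$;
\item[(c)] every element of $\theta(\tilde L)$ is a quotient of two elements of $\cA\otimes_{\tilde\cP_0}\tilde L$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $A$ and $u_0$ from Lemma \ref{reduction}. Let $L$ be generated over $\cP_0$ by the ratios of Laurent coefficients of $\mathbf Y$ at $u_0$, together with the ratios of its Laurent coefficients at $-u_0$. Define $\tilde L$ over $\tilde\cP_0$ in the same way, using $G_+$ at $\pm u_0/\tau$. Propositions \ref{law} and \ref{growth} give $\tilde L\subseteq\tilde\cP$ and $\cG_\ep L=\cG_\ep\tilde L$.

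Extend scalars from $\cG_\ep$ to $\cO$. By Lemma \ref{disjoint}, each $\phi_\ep$ induces an isomorphism from the total ring of fractions of $\cO\otimes_{\cP_0}L$ onto $R(\tilde L)$. Put $\theta=\phi_-\phi_+^{-1}$, so that (a) holds.

Let $G$ denote the expansion of $G_+$ at either point, scaled to have coefficients in $\tilde L$. The maps $\phi_+$ and $\phi_-$ send the scaled expansion of $\mathbf Y(u)$ to unit multiples of $W_+(u)G(u/\tau)$ and $W_-(u)G(-u/\tau)$. Hence $\theta(G)(\tu)$ is a unit multiple of $\Theta(\tu)G(-\tu)$. Since $\tilde L$ is generated by ratios of coefficients taken at the same point, (b) and (c) follow from Proposition \ref{Theta}.
\end{proof}

\section{Eichler integrals and denominators}

In integral weight $k\le0$ the error to modularity is a polynomial, so its two continuations agree. Here we use the coefficients directly. Questions of this kind were raised in \cite{CDT}. For $\Delta$, a strong bound on denominators was obtained in \cite{WYZ} by a determinant method, together with an independence argument similar to our first step. The last step below follows the pattern of Ruzsa's theorem on congruence preserving sequences \cite{Ru}. Write $D=q\,d/dq$.

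\begin{prop}\label{eichler}
Let the $F_i$ be mock modular forms of integral weights $k_i\le0$, and let the $f_i$ be linearly independent weakly holomorphic forms. If the coefficients of $\sum f_iF_i$ lie in a finitely generated ring, then every $F_i$ has zero shadow.
\end{prop}

\begin{proof}
We first separate the terms. Let $K_0$ be the differential field of Puiseux series in $q$ whose coefficients lie in a finitely generated ring, and let $K=K_0(\tau)$. By Bol's identity, $D^{1-k_i}\widehat F_i$ is weakly holomorphic, and it differs from $D^{1-k_i}F_i$ by a constant. So there are primitives $I_{ij}$ of the elements $\tau^jD^{1-k_i}F_i\in K$ such that
\[
F_i=\sum_{0\le j\le-k_i}c_{ij}\tau^{-k_i-j}I_{ij},\qquad c_{ij}\in\C^*.
\]
The $K$-linear relations among primitives modulo $K$ are spanned by constant ones, as one sees by differentiating a shortest relation. Our hypothesis gives a relation whose coefficients $c_{ij}f_i\tau^{-k_i-j}$ are linearly independent over $\C$. Hence every $I_{ij}$ lies in $K$, and every $F_i$ lies in $K_0$.

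Fix $F=F_i$, of level $N$, and put $\kappa=2-k_i$. Let $S$ be the space of weakly holomorphic forms $\varphi=\sum a(n)q^n$ of weight $\kappa$ on $\Gamma(N)$, with algebraic coefficients, for which
\[
\mathcal E=\sum_{n\ne0}a(n)n^{1-\kappa}q^n
\]
is integral outside finitely many primes. The weakly holomorphic forms on $\Gamma(N)$ have a basis with rational coefficients. Specializing the coefficient ring of $F$ to $\overline\Q$ in all possible ways, we see that $D^{\kappa-1}\widehat F$ is a $\C$-linear combination of elements of $S$.

We shall show that every $\varphi\in S$ has trivial period class in $H^1(\Gamma(N),\mathrm{Sym}^{\kappa-2})$. Then $D^{\kappa-1}(\widehat F-f)=0$ for some weakly holomorphic $f$. So the shadow is cuspidal, and $\widehat F-f$ has constant principal parts. The shadow then vanishes by \cite[Prop.~3.5]{BF}.

Suppose first that $\kappa=2$. For large primes $\ell\equiv1\pmod N$ we have $\varphi|U_\ell\equiv a(0)$ modulo $\ell$. Since $U_\ell$ is the Cartier operator, it preserves weight $2$, and so $a(0)=0$. Thus $\mathcal E$ is the primitive of an algebraic differential. As a series in $j^{-1/N}$ it is globally bounded, that is, it becomes integral after rescaling the series and the variable. By a theorem of Andr\'e \cite[Ch.~VIII]{An}, a globally bounded primitive of an algebraic function is algebraic. Hence the periods vanish.

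Now let $\kappa\ge3$, and suppose that some class is nontrivial. The Hecke operators $T_\ell$ with $\ell\equiv1\pmod N$ preserve $S$. So we may assume that the class of $\varphi$ is a nonzero eigenclass, with eigenvalues $a_\ell$. Integrating gives
\begin{equation}\label{hecke}
\ell^{\kappa-1}\mathcal E|U_\ell+\mathcal E(\ell\tau)-a_\ell\mathcal E=R_\ell+c_\ell.
\end{equation}
Here $c_\ell$ is constant, and $R_\ell$ is weakly holomorphic of weight $2-\kappa$ with poles of order $O(\ell)$.

Let $\ell$ be large and completely split in a number field containing all these data, and reduce modulo a prime above $\ell$. The constant $c_\ell$ is integral, since no form of weight $2-\kappa$ is congruent to $1$. Reductions of modular forms are rational functions on the Igusa curve, and $D$ is a derivation of its function field \cite{Gr}. If $a_\ell\not\equiv0$, then \eqref{hecke} gives $D\mathcal E\equiv-DR_\ell/a_\ell$. If $a_\ell\equiv0$, it gives $\mathcal E^\ell\equiv R_\ell+c_\ell$. In that case $\mathcal E$ itself lies in the function field, because the completion at a cusp is a separable extension. In both cases, $D\mathcal E$ reduces to a function of degree $O(\ell^c)$ on the Igusa curve, where $c$ is an absolute constant.

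Fix $r>2c+2$. The same conclusion holds, at level $2^rN$, for the $r$ series $\mathcal E_i=\mathcal E(2^i\tau)$. By the Eichler--Shimura isomorphism, their classes are linearly independent. The Zariski closure of their joint monodromy group is an extension of $\mathrm{SL}_2$ by a subrepresentation of $(\mathrm{Sym}^{\kappa-2})^r$. If this subrepresentation were proper, some nonzero combination of the classes would come from an algebraic cocycle of $\mathrm{SL}_2$, and so would vanish. Hence we may add arbitrary polynomials of degree at most $\kappa-2$ to the $\mathcal E_i$ without disturbing algebraic relations. It follows that the $D\mathcal E_i$ are algebraically independent over $\C$.

For large $m$, the series $g_i=\Delta^mD\mathcal E_i$ and their conjugates have polynomially bounded coefficients. The common denominator of the first $n$ coefficients is also polynomially bounded, since only finitely many primes occur in it. By Siegel's lemma, for large $w$ there is a nonzero homogeneous polynomial of degree $w$ in the $g_i$, with integral coefficients, which vanishes to order $n\gg w^{r-1}$ and whose leading coefficient has height at most $n^{O(w)}$.

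Its reduction has degree $O(w\ell^c)$ on the Igusa curve. So the reduction vanishes identically whenever $\ell$ is less than a small multiple of $(n/w)^{1/c}$. By Chebotarev's theorem and the product formula, $(n/w)^{1/c}\ll w\log n$. This is false for large $w$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin by continuing the error to modularity. Let $F$ be a mock modular form of weight $k\le1$. Define $\widehat F^0$ by $\widehat F(\tau)=\tau^{-k}\widehat F^0(-1/\tau)$. Let $F^0$ be its holomorphic part and $\sum b(n)q^n$ its shadow. Put
\[
h(\tau)=\tau^kF(\tau)-F^0(-1/\tau).
\]

\begin{lem}\label{period}
The function $h$ extends to elements $h^\ep\in\cG_\ep$. On the lower half-plane, the function $E=h^--(-1)^{2k}h^+$ is zero if $k\le0$ is an integer. Otherwise it is a nonzero constant times
\[
\sum_{n\ge0}\overline{b(n)}\,p^n\quad(k=1),\qquad\qquad\sum_{n>0}\overline{b(n)}\,n^{k-1}p^n\quad(k\notin\Z).
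\]
\end{lem}

\begin{proof}
Let $g$ be the shadow of $F$, with constant term $g_0$. The nonholomorphic part of $\widehat F$ is $F^*(\tau,\bar\tau)$, where for $\im w<0$
\[
F^*(\tau,w)=c_k\left(\int_w^{-i\infty}\frac{\overline{g(\bar t)}-\overline{g_0}}{(\tau-t)^k}\,dt+\overline{g_0}\,\frac{(\tau-w)^{1-k}}{1-k}\right).
\]
Here $c_k\ne0$, and the last quotient is replaced by $\log(\tau-w)$ if $k=1$. By the modularity of $\widehat F$ and the identity theorem,
\[
h(\tau)=F^{0*}(-1/\tau,-1/w)-\tau^kF^*(\tau,w)
\]
for every such $w$. The right side is holomorphic off a path which runs from $0$ through $w$ to $-i\infty$. Pushing this path towards either half of the real axis gives the continuations $h^\ep$. They have polynomial growth at $0$ in the relevant sectors.

For integral $k$, the difference $h^--h^+$ is the jump across the first part of the path. It vanishes for $k\le0$, and for $k=1$ it is given by Cauchy's formula. For $k\notin\Z$, let $\tau$ tend to $w$ from the two sides. The two values of $\tau^k$ are opposite. So $h^++h^-=2F^{0*}(-1/\tau,-1/\tau)$, and termwise integration gives the result.
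\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that (iii) implies (i). Products of multisums are multisums. A weakly holomorphic form becomes holomorphic, of integral weight at least two, after multiplication by a power of $\eta$. By \cite{KM}, every such form on $\Gamma(N)$ with $N\ge3$ is a polynomial in Eisenstein series of weight one. These are linear combinations of multisums, and $1/\eta$ is a multisum. The same holds for $E_2$, since a factor $n$ in a summand can be written as $\sum_{1\le j\le n}1$.

By \cite[Ch.~1]{Zw}, the specializations of Zwegers' Appell--Lerch sum $\mu(u,v;\tau)$ at torsion points, multiplied by powers of $q$, have shadows spanning the unary theta series of weight $3/2$. Taking one derivative in $u$ gives those of weight $1/2$ (compare \cite{BFO}). All of these functions are linear combinations of multisums. Forms with the same shadow differ by a weakly holomorphic form, so (i) follows. Clearly (i) implies (ii).

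Now assume (ii), and let $k_i$ be the weight of $F_i$. If $k_i\ge2$, the shadow is constant. If $k_i=3/2$, it is a combination of unary theta series by the Serre--Stark theorem \cite{SS}. By what we have just proved, we may subtract these terms. After multiplying by a power of $\eta$, we may also assume that $f_i$ has weight $-k_i$. Replacing $q$ by a power of $q$ does not affect (iii). So we may apply Theorem \ref{reflection} with $H$ and all the $f_i$ in $L$.

Put $f_i^0=\tau^{-k_i}f_i(\tau)$ and $H^0=\sum f_i^0F_i^0(-1/\tau)$. These lie in $\tilde\cP$, and
\begin{equation}\label{transform}
H=H^0+\sum_if_i^0h_i.
\end{equation}
They also lie in $\cG_+L=\cG_+\tilde L$. By Lemma \ref{disjoint}, they therefore lie in $\tilde L$.

The $f_i^0$ are linearly independent over $\tilde\cP_0$. Indeed, let $\sum r_if_i^0=0$ be a shortest relation, with $r_1=1$. By Lemma \ref{disjoint}, the coefficients of the equivalent relation $\sum r_i\tau^{k_1-k_i}f_i=0$ lie in $\cP_0$. Being meromorphic at $\tau=0$ forces each $r_i$ to be constant, and periodicity then forces $k_i=k_1$ whenever $r_i\neq0$. This contradicts the independence of the $f_i$.

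Apply part (a) of Theorem \ref{reflection} to $f_i=\tau^{k_i}f_i^0$ and then to \eqref{transform}. With $E_i$ as in Lemma \ref{period}, we obtain
\begin{equation}\label{key}
\theta(f_i^0)=(-1)^{2k_i}f_i^0,\qquad \theta(H^0)=H^0+\sum_iE_i\otimes f_i^0.
\end{equation}
Applying $\theta$ once more and using (b) gives
\[
2\sum_{k_i=1}E_i\otimes f_i^0=0.
\]
Hence $E_i=0$ whenever $k_i=1$, and these $F_i$ have zero shadow.

By (c) and \eqref{key}, the element $\sum E_i\otimes f_i^0$ is a quotient of two elements of $\cA\otimes\tilde L$. Clear the denominator, and apply an $\cA$-linear map $\lambda:\cO\to\cA$ with $\lambda(1)=0$. This gives $\sum\lambda(E_i)\otimes f_i^0=0$. As $\lambda$ is arbitrary, every $E_i$ lies in $\cA$.

Suppose that $k_i\notin\Z$. Then the numbers $\overline{b(n)}n^{k_i-1}$ lie in a finitely generated field, and so do the coefficients $\overline{b(n)}$ of a modular form. Such a field has only finitely many quadratic subfields. So the $n$ with $b(n)\ne0$ lie in finitely many square classes. By a theorem of Vign\'eras \cite{Vi}, a nonzero modular form with this property has weight $1/2$ or $3/2$ and is a linear combination of unary theta series. Their span is stable under $\tau\mapsto-1/\tau$, so $F_i$ is of theta type.

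Finally, subtract all the terms treated so far. The remainder still satisfies (ii), so its coefficients lie in a finitely generated ring. It involves only integral weights $k_i\le0$, and Proposition \ref{eichler} completes the proof.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{main} shows that whenever the Bailey machinery produces a multisum \eqref{multisum} which is mixed mock modular, that multisum can be expressed through Appell--Lerch sums, their first derivatives, $E_2$ and modular forms. The theorem does not decide whether a given multisum is mixed mock modular.

We have also not shown that integrality of the coefficients alone implies (iii). For factors of weight one or of half-integral weight, our proof uses the $q$-difference equations in an essential way. It would be interesting to allow noncongruence subgroups, or parameters $c_i$ which are not torsion.

Since Theorem \ref{reflection} applies to every multisum, it should also restrict the mock modular forms of higher depth which are $q$-hypergeometric. Finally, it would be desirable to compute $\theta$ directly from a Bailey pair. This would give an explicit rule for the substitution $q\to q^{-1}$ along the Bailey chain.

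\end{document}
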